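\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\dv}{\mathrm{div}}

\begin{document}

\title{Prime values of inseparable polynomials and\\ the Conrad--Conrad--Gross conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Bateman--Horn prediction can fail for a polynomial over $\mathbb F_q[T]$ which is inseparable. Conrad, Conrad and Gross traced this failure to a bias of the M\"obius function and conjectured a corrected asymptotic formula for the number of prime values. We prove their conjecture, with a power saving and in every characteristic, for each fixed $q$ larger than an explicit bound depending only on the degree of the polynomial. The proof rests on a vanishing theorem for the $\ell$-adic cohomology of the variety of divisors of values of the polynomial.
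\end{abstract}

\section*{Introduction}

Fix a power $q$ of a prime $p$. The letter $\pi$ denotes a monic irreducible element of $\mathbb F_q[T]$, and $|\pi|=q^{\deg\pi}$. Let $F\in\mathbb F_q[T][X]$ be irreducible, of degree $d\geq1$ in $X$, and let $h$ be the degree in $T$ of its leading coefficient. If $f\in\mathbb F_q[T]$ has large degree $n$, then $F(f)=F(T,f(T))$ has degree
$$N=dn+h.$$
Let $\rho(\pi)$ be the number of roots of $F$ modulo $\pi$. We say that $F$ has \emph{no local obstruction} if $\rho(\pi)<|\pi|$ for all $\pi$. In that case the product
$$\mathfrak S(F)=\prod_\pi\frac{1-\rho(\pi)/|\pi|}{1-1/|\pi|},$$
ordered by degree, converges to a positive number. The heuristic of Bateman and Horn \cite{BH} predicts that
$$\mathcal N_F(n)=\#\{f\in\mathbb F_q[T]:\ \deg f=n,\ F(f)\hbox{ is irreducible}\}$$
is asymptotic to $\mathfrak S(F)(q-1)q^n/N$.

This prediction is false in general. Swan \cite{Sw} observed that $f^8+T^3$ is reducible for every $f\in\mathbb F_2[T]$. Let $P$ be the largest power of $p$ such that $F\in\mathbb F_q[T][X^P]$, so that $F$ is inseparable exactly when $P>1$. Examples like Swan's are explained by the following property of the M\"obius function $\mu$.

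\begin{theorem}[Conrad--Conrad--Gross, {\cite[\S\S4--5]{CCG}}]\label{periodic}
Suppose $P\geq3$. There is a monic $M\in\mathbb F_q[T]$ such that, for $f$ of large degree, $\mu(F(f))$ depends only on the degree of $f$, its leading coefficient and its class modulo $M$.
\end{theorem}

The condition $P\geq3$ says that $F$ is a polynomial in $X^p$ if $p$ is odd, and in $X^4$ if $p=2$. Replacing $M$ by a multiple, we assume that $M(T)$ vanishes at the finitely many singular points of the plane curve $F=0$. If $F$ has no local obstruction, let $\bar\mu_F(n)$ be the mean value of $\mu(F(f))$ over the $f$ of degree $n$ for which $F(f)$ is prime to $M$. For large $n$ it does not depend on $M$, by the Chinese remainder theorem.

\begin{conjecture}[Conrad--Conrad--Gross, {\cite[Conjecture 6.2]{CCG}}]\label{conj}
If $P\geq3$ and $F$ has no local obstruction, then as $n\to\infty$,
$$\mathcal N_F(n)=\big(1-\bar\mu_F(n)+o(1)\big)\,\mathfrak S(F)\,\frac{(q-1)q^n}{N}.$$
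\end{conjecture}

Thus the M\"obius bias should be the only global obstruction. If $\bar\mu_F(n)=1$ there are no prime values, and if $\bar\mu_F(n)=-1$ there should be twice as many as the local densities suggest.

Earlier asymptotic results concern separable polynomials. Entin \cite{E} treats the limit in which $n$ is fixed and $q\to\infty$. For fixed $q$ one has the following.

\begin{theorem}[Sawin--Shusterman, \cite{SS1,SS2}]
Let $p$ be odd.

(i) If $q>685090p^2$, the Hardy--Littlewood formula for twin primes holds in $\mathbb F_q[T]$.

(ii) If $q>2^{10}3^2e^2p^4$, the Bateman--Horn formula holds for the values at monic arguments of every monic irreducible quadratic polynomial over $\mathbb F_q[T]$.
\end{theorem}

Both results rely on cancellation in sums of $\mu$ over polynomial values, which is what breaks down for inseparable $F$. We know of no earlier case of Conjecture \ref{conj} with a nonzero main term. Our main result is the following.

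\begin{theorem}\label{main}
Let $F$ be irreducible with no local obstruction, and suppose $P\geq3$. If $q\geq(d+2)^{30000d^3}$, then
$$\mathcal N_F(n)=\big(1-\bar\mu_F(n)\big)\,\mathfrak S(F)\,\frac{(q-1)q^n}{N}+O\big(q^{(1-\delta)n}\big),\qquad \delta=\frac1{4000d^2}.$$
The implied constant depends on $F$ and $q$. In particular, Conjecture \ref{conj} holds for $F$.
\end{theorem}

Since $d\geq p$, the hypothesis requires $q$ to be a large power of $p$. We do not prove the conjecture for smaller $q$, and we have not tried to optimize the constants.

To detect primes we use the sums
$$S_i=\sum_{\substack{f\ \mathrm{monic}\\ \deg f=n}}\ \sum_{\substack{D\mid F(f),\ D\ \mathrm{monic}\\ \deg D=i}}\mu(D).$$
The values of $i$ near $0$ produce the Bateman--Horn term, and the values near $N$ produce the correction. The difficulty is to show that the other values contribute only to the error. This follows from the next theorem, in which $q$ is arbitrary.

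\begin{theorem}\label{middle}
Let $F$ be irreducible with $P\geq3$, and suppose that the curve $F=0$ in $\mathbb A^2$ is smooth. Let $n$ be large in terms of $F$, and put $r=\lfloor n/(800d^2)\rfloor$. For $n/2\leq i\leq N-n/2$, we have
$$|S_i|\leq3(d+2)^{8N}q^{n-r/2}.$$
\end{theorem}

Up to sign, $S_i$ is the sum of the traces of a rank one sheaf on the variety of pairs $(f,D)$. We show that its cohomology vanishes in degrees less than $r$. This variety is finite \'etale over the affine space of polynomials $f$, so all the ramification lies at infinity. A Lefschetz argument for maps with large fibers, in the spirit of Sommese \cite{So}, reduces the problem to boundary points at which $D$ and $F(f)/D$ have many common multiple roots. At such a root the local monodromy contains an alternating group. The simple roots contribute an oscillating phase, whose critical locus we show to be small.

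Sawin \cite{Sa} estimates sums of factorization functions by combining vanishing cycles with Katz's bound \cite{K} for Betti numbers, and local product decompositions along a boundary are used in \cite{SS2}. We use both techniques.

We record two consequences of Theorem \ref{main}.

\begin{corollary}
Under the hypotheses of Theorem \ref{main}, $F$ has infinitely many irreducible values if and only if there are infinitely many $f$ such that $F(f)$ is prime to $M$ and $\mu(F(f))=-1$.
\end{corollary}

\begin{proof}
The condition is clearly necessary. If it holds, then $\bar\mu_F(n)<1$ for infinitely many $n$. By Theorem \ref{periodic}, the sequence $\bar\mu_F(n)$ takes only finitely many values, so the main term dominates for these $n$.
\end{proof}

\begin{corollary}
Let $p$ be odd, let $q\equiv1\pmod4$, and suppose $q\geq(p+2)^{30000p^3}$. The number of monic irreducible polynomials of degree $pn$ with derivative $1$ is zero for even $n$, and is asymptotic to $2q^n/(pn)$ for odd $n$.
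\end{corollary}

\begin{proof}
These are the irreducible values of $F=X^p+T$ at monic $f$ of degree $n$. We have $\rho(\pi)=1$ for all $\pi$. The discriminant of $F(f)$ is $\pm1$, so $\mu(F(f))=(-1)^n$ by Pellet's formula. Now apply formula (\ref{normalized}) of \S4, which is the form of Theorem \ref{main} for monic $f$.
\end{proof}

In \S1 we compute the local monodromy at infinity and prove a local vanishing statement. The set of points where this statement does not apply is estimated in \S2. Theorem \ref{middle} is proved in \S3 and Theorem \ref{main} in \S4.

\section{Monodromy at Infinity and Nearby Cycles}

In \S\S1--3, $F$ is as in Theorem \ref{middle} and $n$ is large. We work over an algebraic closure $k$ of $\mathbb F_q$. Fix a prime $\ell\neq p$ and a nontrivial character $\psi:\mathbb F_p\to\Ql^\ast$. We write $\mathcal L_\psi(\phi)$ for the Artin--Schreier sheaf of a function $\phi$.

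Let $C^\circ$ be the curve $F=0$ and let $C$ be its smooth compactification, which may be disconnected. The map $T:C\to\mathbb P^1$ has degree $d$, and its inseparable degree is $P$ on each component. Hence $T=U^P$ for a separable map $U:C\to\mathbb P^1$. As $T$ and $X$ generate the function field of each component, $X'=dX/dU$ does not vanish identically on any component.

Let $V=H^0(\mathbb P^1,\mathcal O(n))$ be the space of polynomials of degree $\leq n$, and let $t=t(f)$ be the coefficient of $T^n$. Let $H$ be the part of the polar divisor of $X$ which lies over $\mathbb A^1$. For $f\in V$ put
$$s_f=f(T)-tX\in H^0\big(C,T^\ast\mathcal O(n)(H)\big).$$
If $t\neq0$, the divisor of $s_f$ is the intersection of $C^\circ$ with the graph of $f/t$. It consists of $N$ distinct points. Indeed, $\partial F/\partial X=0$, so a multiple root of $F(f/t)$ would give a singular point of $C^\circ$. If $t=0$ and $f\neq0$, then
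\begin{equation}\label{boundary}
\dv(s_f)=T^\ast\dv(f)+H,
\end{equation}
where $\dv(f)$ has degree $n$ and contains $\infty$. In particular $\deg H=h$.

We shall need a finite list of algebraic functions. View the roots $X$ of $F$ in a separable closure of $k(U)$, and let $\mathcal B$ be the $\mathbb F_P$-span of all the elements
$$X\cdot(X')^{-P/(P-1)}.$$
This set is finite and Galois stable. For $0\neq B\in\mathcal B$, let $a\geq0$ be minimal such that $b=B^{p^a}$ is separable over $k(T)$. We call $(b,a)$ an \emph{admissible pair}. If $a>0$, then $b'=db/dT\neq0$ by minimality. Choose a finite set $\Sigma\subset\mathbb P^1$, containing $\infty$ and $T(H)$, such that the following hold over its complement. The map $U$ is \'etale, $X'$ is a unit, every $b$ is an unramified unit, and $b'$ is a unit whenever $a>0$.

Now fix $0\neq f_0\in V$ with $t(f_0)=0$. Let $\mathcal O$ be the strict henselization of $V$ at $f_0$. Let $\mathcal M$ be the geometric generic fiber of $\mathrm{Spec}\,\mathcal O$ over the strict henselization of the $t$-line at $0$. It is connected and normal. Over $\mathcal O$, the divisor of $s_f$ is a disjoint union of finite flat pieces $\Omega_y$, indexed by the zeros $y$ of $s_{f_0}$. These pieces are \'etale over $\mathcal M$. Given integers $0\leq i_y\leq\deg\Omega_y$, define lisse sheaves on $\mathcal M$ by
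$$\mathcal F_x=\bigotimes_{T(y)=x}\bigwedge\nolimits^{i_y}\Ql[\Omega_y],\qquad \mathcal F=\bigotimes_{x\in\mathbb P^1}\mathcal F_x,$$
where $\Ql[\Omega_y]$ is the permutation sheaf. A zero of $f_0$ is called \emph{ordinary} if it is simple and lies outside $\Sigma$. Fix $s$ with $s^{P-1}=t$.

\begin{lemma}\label{simple}
Let $x$ be an ordinary zero of $f_0$. Let $z\in\mathcal O$ be the root of $f$ which lifts $x$, and choose $\theta\in\mathcal O$ with $\theta^{P-1}=f'(z)$. Then $\mathcal F_x$ is a direct sum of constant sheaves and sheaves of the form
$$\mathcal L_\psi\big(b(z)(\theta/s)^{p^a}\big),\qquad (b,a)\hbox{ admissible}.$$
\end{lemma}

\begin{proof}
Let $y$ lie over $x$, and regard $X$ as a function of $U$ near $y$. We solve the equation $f(U^P)=tX(U)$ in the integral closure $\mathcal O'$ of $\mathcal O$ in an algebraic closure of its fraction field. This is a henselian local ring. Put $u=z^{1/P}$, $\tau=t/f'(z)$ and $U=u+\xi$. The equation takes the form
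\begin{equation}\label{nearroot}
\xi^P-\tau X'(u)\xi-\tau X(u)=t\xi^2E_1(\xi)+t^2E_2(\xi),
\end{equation}
with $E_1,E_2$ in the henselization of $\mathcal O'[\xi]$ at the origin. Put $\sigma=(\tau X'(u))^{1/(P-1)}$. The roots of the left side are the elements $\sigma v$ with
\begin{equation}\label{AS}
v^P-v=X(u)X'(u)^{-P/(P-1)}\,\theta/s,
\end{equation}
and they are divisible by $t^{1/P}$ in $\mathcal O'$.

Substitute $\xi=\sigma(v+v_1)$ in (\ref{nearroot}) and divide by $\sigma^P$. The left side becomes $v_1^P-v_1$. The right side becomes divisible by a positive power of $t$, because
$$\min\Big(1+\frac2P,\,2\Big)>\frac P{P-1}\qquad\hbox{for }P\geq3.$$
By Hensel's lemma there is a unique solution $v_1$ in the maximal ideal. Different roots $v$ differ by units, so they give different $\xi$. We obtain a bijection between the roots of (\ref{AS}) and the $P$ points of $\Omega_y$. It commutes with the automorphisms of $\mathcal O'$ fixing $\mathcal O$ and $s$.

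Radicial extensions do not change \'etale covers. So over $\mathcal M$, the cover $\Omega_y$ is the $\mathbb F_P$-torsor (\ref{AS}), and $\mathcal F_x$ is a sum of characters of $\prod_y\mathbb F_P$. Each of them has the form $\mathcal L_\psi(B(u)\theta/s)$ with $B\in\mathcal B$. It remains to use $\mathcal L_\psi(\phi)\cong\mathcal L_\psi(\phi^p)$.
\end{proof}

\begin{lemma}\label{multiple}
Let $x\notin\Sigma$ be a zero of $f_0$ of order $e\geq6$. The image $G$ of $\pi_1(\mathcal M)$ in the product of the symmetric groups of the $\Omega_y$ with $T(y)=x$ contains the product of their alternating groups. If $2\leq i_y\leq Pe-2$ for one such $y$, then $H^0(\mathcal M,\mathcal F_x)=0$.
\end{lemma}

\begin{proof}
Translate $T$ and $U$ so that $x=0$. Each $\Omega_y$ has degree $Pe\geq18$. Fix $y$ over $x$.

We first show that $G$ is $6$-transitive on $\Omega_y$. Put $t=\lambda^{Pe-1}$. Let $R$ be a discrete valuation ring finite over $k[[\lambda]]$, and let $A$ be the $\lambda$-adic completion of $R[c_0,\ldots,c_{e-1}]$. The polynomial
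$$f=f_0+t(T^n+X(y))+\sum_{j<e}c_j\lambda^{P(e-j)}T^j$$
defines a homomorphism $\mathcal O\to A$. Setting $U=\lambda u$, we find
$$\lambda^{-Pe}s_f\equiv\gamma u^{Pe}+\sum_{j<e}c_ju^{Pj}-X'(y)u\pmod\lambda$$
with $\gamma\in k^\ast$. The right side has nonzero constant derivative, so it defines a finite \'etale cover of $\mathbb A^e_k$. By Hensel's lemma, the lift of this cover to $A$ is isomorphic to $\Omega_y$ over $A[1/\lambda]$. Over $\mathbb A^e_k$, the scheme of $6$-tuples of distinct roots is connected. Indeed, by Vandermonde's determinant it is an affine bundle over the space of distinct $(u_1,\ldots,u_6)$. Its lift to $A$ is connected and regular, and so has connected generic fiber. This holds for every $R$, which proves the claim. A $6$-transitive group contains the alternating group; this is a consequence of the classification of finite simple groups \cite{Ca}.

Next let $y'\neq y$ lie over $x$. We show that $\Omega_y$ and $\Omega_{y'}$ are not isomorphic over $\mathcal M$. Let $R$ be a discrete valuation ring finite over $k[[t]]$, with uniformizer $\varpi$. Over $R[[c]]$ consider
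$$f=f_0+t(T^n+X(y))+cT.$$
The point $y$ is a section of $\Omega_y$ over this ring. If the two covers were isomorphic, then for some $R$ the cover $\Omega_{y'}$ would have a section over $R[[c]][1/t]$, and hence over $R[[c]]$ by normality. Let $z$ be its $T$-coordinate, which lies in the maximal ideal. Since $X(y')\neq X(y)$, we get
$$z(c+zg)=t\cdot\hbox{unit}$$
for some $g\in R[[c]]$. Both factors on the left are nonunits. By unique factorization both are divisible by $\varpi$. Then $\varpi$ divides $c$, which is absurd.

The commutator subgroup $G'$ of $G$ maps onto each alternating group. Suppose it does not map onto the product of two of them. By Goursat's lemma its image there is the graph of an isomorphism, which is induced by a $G'$-equivariant bijection $\Omega_y\to\Omega_{y'}$. Such a bijection is unique, so it is $G$-equivariant. We have just excluded this. A subgroup of a product of nonabelian simple groups which maps onto every factor and every pair of factors is the whole product. This proves the first assertion.

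For the second, take a basis vector of $\bigwedge^{i_y}\Ql[\Omega_y]$, given by a subset of $\Omega_y$. The product of a transposition inside the subset and a transposition outside it is even and multiplies this vector by $-1$. So the alternating group of $\Omega_y$ has no invariants.
\end{proof}

Let $z_1,\ldots,z_m\in\mathcal O$ be the roots of $f$ lifting the ordinary zeros of $f_0$, and choose $\theta_j$ with $\theta_j^{P-1}=f'(z_j)$. A \emph{phase} at $f_0$ is a function
\begin{equation}\label{phase}
\Phi=\sum_{j\in J}b_j(z_j)\theta_j^{p^a},
\end{equation}
where $J\subset\{1,\ldots,m\}$ is nonempty and the $(b_j,a)$ are admissible pairs with the same $a$. Let $\Delta$ be the divisor obtained from $\dv(f_0)$ by removing the ordinary zeros, and put
$$\nu=\deg\Delta=n-m,\qquad W=d\Delta+T_\ast H+\infty,\qquad w=\deg W=d\nu+h+1.$$
We say that $f_0$ is \emph{critical} if the differential at $f_0$ of some phase vanishes on the subspace $H^0(\mathbb P^1,\mathcal O(n)(-W))$ of $V$.

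\begin{proposition}\label{local}
Suppose that $w\leq n$ and that $f_0$ is not critical. Suppose that
$$3P\leq i_y\leq\deg\Omega_y-3P$$
for $r$ points $y$ with distinct images $x_1,\ldots,x_r\in\mathbb P^1-\Sigma$. Then $H^j(\mathcal M,\mathcal F)=0$ for $j<r$.
\end{proposition}

\begin{proof}
For $1\leq l\leq r$, let $\Omega_l$ be the union of the $\Omega_y$ over $x_l$. Let $\Omega_0$ be the union of the remaining $\Omega_y$ which do not lie over ordinary zeros. For an effective divisor $\Omega$ on $C$, the restriction $s_f|_\Omega$ depends only on $t$ and on $f|_{T_\ast\Omega}$. For $l\geq1$, let $\mathcal W_l$ be the scheme of triples
$$(t,\Omega,g),\qquad \Omega\in\Sym^{\deg\Omega_l}C,\quad g\in H^0(T_\ast\Omega,\mathcal O(n)),\quad (g(T)-tX)|_\Omega=0.$$
Define $\mathcal W_0$ in the same way, except that $g$ is a section over $T_\ast\Omega+\infty$ and $t$ is its value at $\infty$. Let $\mathcal W$ be the fiber product of $\mathcal W_0,\ldots,\mathcal W_r$ over the $t$-line.

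The scheme of tuples $(f,\Omega_0,\ldots,\Omega_r)$ with $s_f|_{\Omega_l}=0$ is \'etale over $V$ at our point, since each $\Omega_l$ is open and closed in $\dv(s_f)$. Restricting $f$ therefore gives a map
$$\alpha:\mathrm{Spec}\,\mathcal O\to\mathcal W.$$
As $w\leq n$, restriction from $V$ to divisors of degree $w$ is a surjection of vector bundles, and $\alpha$ is obtained from it by base change. So $\alpha$ is essentially smooth, and the tangent space of its fiber at $f_0$ is $H^0(\mathbb P^1,\mathcal O(n)(-W))$. For the same reason, the map to each $\mathcal W_l$ is essentially smooth.

The factors of $\mathcal F$ belonging to $\Omega_l$ come from a sheaf $\mathcal G_l$ on the generic fiber of an \'etale neighborhood in $\mathcal W_l$. Put $\mathcal G=\mathcal G_0\boxtimes\cdots\boxtimes\mathcal G_r$. By Lemma \ref{simple}, $\mathcal F$ is a direct sum of sheaves of the forms
$$\alpha^\ast\mathcal G\qquad\hbox{and}\qquad\alpha^\ast\mathcal G\otimes\mathcal L_\psi\big(\widetilde\Phi/s^{p^a}\big).$$
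Here $a$ is the largest exponent occurring in the summand, and $\widetilde\Phi\in\mathcal O[s]$ is congruent to a phase modulo $s$. The cohomology of $\mathcal M$ is the stalk of the nearby cycles $R\Psi$. This functor commutes with smooth pullback and with external products \cite[\S4]{I}.

Consider a summand of the first form. Each $x_l$ is a zero of order at least $6$. By Lemma \ref{multiple}, the stalk of $R\Psi\mathcal G_l$ lies in degrees $\geq1$ for $l\geq1$. The stalk of $R\Psi\mathcal G_0$ lies in degrees $\geq0$. Their tensor product lies in degrees $\geq r$.

Consider a summand of the second form. Since $f_0$ is not critical, the map $(\alpha,\widetilde\Phi)$ to $\mathcal W\times\mathbb A^1$ is essentially smooth after base change to the $s$-line. If $\xi$ is the coordinate on $\mathbb A^1$, the nearby cycles of $\mathcal L_\psi(\xi/s^{p^a})$ at $s=0$ vanish everywhere on $\mathbb A^1$. This is the local acyclicity at infinity of the kernel of the Fourier transformation \cite[1.3.1.2]{L}. So this summand has no cohomology.
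\end{proof}

\section{The Critical Locus}

Put $\beta=\lfloor n/(100d)\rfloor$, and let $\mathbb P^n$ be the space of lines in $V$. The invariant $\nu$ and the property of being critical are unchanged by scaling $f$. If $\nu\leq2\beta$, then for large $n$
\begin{equation}\label{sizes}
0.99n\leq m\leq n,\qquad w\leq n/40.
\end{equation}

\begin{proposition}\label{critical}
The points $[f]\in\mathbb P^n$ with $t(f)=0$ which are critical or satisfy $\nu>2\beta$ lie in a closed subset of dimension at most $n-\beta$.
\end{proposition}

\begin{proof}
The set in question is constructible. Every point of $\Delta$ is multiple or lies in $\Sigma$. So for given $\nu$, the divisor $\Delta$ moves in a family of dimension at most $\nu/2$. This disposes of the case $\nu>2\beta$.

Now fix $\Delta$ with $\nu\leq2\beta$, and write
$$f=g\Pi,\qquad \Pi=\prod_{j=1}^m(T-z_j),$$
with $g$ fixed. It suffices to show that the critical tuples $(z_1,\ldots,z_m)$ form a set of dimension at most $m-\beta$. Pass to a finite \'etale cover of the space of tuples on which all the $b(z_j)$ and $\theta_j$ are defined. Fix a phase (\ref{phase}), and let $\Gamma$ be an irreducible component of the corresponding critical set, with its reduced structure. Assume that $\dim\Gamma>m-\beta$.

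We first compute $d\Phi$. If $a=0$, then $\theta_j=\theta_j^P/f'(z_j)$ gives
$$b_j(z_j)\theta_j=\theta_j^P\,\mathrm{Res}_{z_j}\frac{b_j(T)\,dT}{f},$$
and $\theta_j^P$ has zero differential. If $a>0$, then $\theta_j^{p^a}$ has zero differential, while $dz_j(\dot f)=-\mathrm{Res}_{z_j}(\dot f\,dT/f)$. In both cases
$$d\Phi(\dot f)=-\sum_{j=1}^m\mathrm{Res}_{z_j}\frac{R_j\dot f\,dT}{f^2},\qquad
R_j=\begin{cases}\theta_j^P\,b_j(T)&\hbox{if }a=0,\\ \theta_j^{p^a}b_j'(z_j)f(T)&\hbox{if }a>0,\end{cases}$$
where we put $b_j=0$ for $j\notin J$.

Let $W_0$ be the monic polynomial defining the finite part of $W$, and put $G=W_0/g^2$. This is a fixed rational function, and it is a unit at each $z_j$. Let $R$ be the polynomial of degree $<2m$ such that
\begin{equation}\label{interp}
R\equiv R_jG\pmod{(T-z_j)^2}\qquad(j=1,\ldots,m).
\end{equation}
By the choice of $\Sigma$, we have $R\neq0$. The relevant tangent vectors are $\dot f=W_0u$ with $\deg u\leq n-w$. So on $\Gamma$ the residue at infinity of $Ru\,dT/\Pi^2$ vanishes for all such $u$. It follows that
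\begin{equation}\label{degree}
\deg R\leq2m-2-(n-w)\leq m+w\qquad\hbox{on }\Gamma.
\end{equation}
Since $R$ has a double zero at $z_j$ for $j\notin J$, we get $|J|\geq(m-w)/2\geq0.48n$.

We claim that there is a set $I_0$ of at most $0.35n$ indices with the following property. Let $K_0\subset k(\Gamma)$ be generated by the $z_l$ and $f'(z_l)$ with $l\in I_0$. Then $f'(z_j)$ is algebraic over $K_0(z_j)$ for every $j\in J$.

\medskip
\emph{Case 1. $a>0$.} By (\ref{interp}) and (\ref{degree}), we have $R=\Pi Q$ with $\deg Q\leq w$, and
$$Q(z_j)=\theta_j^{p^a}\,(b_j'gG)(z_j)\qquad(j=1,\ldots,m).$$
Take any $w+1$ indices for $I_0$. By interpolation, the coefficients of $Q$ are algebraic over $K_0$. The same equation for $j\in J$ then proves the claim.

\medskip
\emph{Case 2. $a=0$.} There is a set $A$ of $\dim\Gamma$ indices such that the $z_l$ with $l\in A$ are \'etale coordinates on a dense open subset of $\Gamma$. Take a point of this subset and an index $j\in A$. Consider the formal curve in $\Gamma$ along which $z_j$ becomes $z_j+\epsilon$ and the other $z_l$ with $l\in A$ stay fixed. Along this curve every $\theta_l^P$ is constant modulo $\epsilon^P$. We have $2(|A|-1)>m+w$. So the congruences (\ref{interp}) for $l\in A-\{j\}$, together with (\ref{degree}), show that $R$ is also constant modulo $\epsilon^P$. Evaluate the $j$-th congruence at $T=z_j+\epsilon$. We find that, at the chosen point,
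$$R\equiv\theta_j^P\,b_jG\pmod{(T-z_j)^P}.$$
This holds for all $j\in A$ on a dense open subset, hence over $k(\Gamma)$. Choose $I_0\subset A$ with $\lfloor(m+w)/3\rfloor+1$ elements. Since $P\geq3$, Hermite interpolation shows that the coefficients of $R$ are algebraic over $K_0$. The equations $R(z_j)=\theta_j^P(b_jG)(z_j)$ for $j\in J$ now prove the claim.

\medskip
Choose $I_1\subset J-I_0$ with $\lceil n/10\rceil$ elements, and put $I=I_0\cup I_1$. Then $2|I|\leq m$. Consider the map
$$(z_1,\ldots,z_m)\mapsto\big(z_j,f'(z_j)\big)_{j\in I}.$$
The kernel of its differential consists of the variations of $\Pi$ with a double zero at each $z_j$, $j\in I$. So the map is smooth, with fibers of dimension $m-2|I|$. By the claim, the image of $\Gamma$ has dimension at most $2|I|-|I_1|$. Therefore $\dim\Gamma\leq m-n/10\leq m-\beta$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{middle}}

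Consider the variety of pairs $(f,D)$, where $f$ is monic of degree $n$ and $D$ is a monic divisor of $F(f)$ of degree $i$. It is defined over $\mathbb F_q$, and it is finite \'etale over $\mathbb A^n$ because $F(f)$ is always squarefree. We identify $D$ with a subdivisor of $\dv(s_f)$ on $C$. Let $Y$ be the open and closed part on which $D$ has the same degree on all components of $C$. Frobenius permutes these components transitively, so $Y$ contains all the $\mathbb F_q$-points. If $Y$ is empty there is nothing to prove.

Let $\mathcal L$ be the determinant of the permutation sheaf of the roots of $D$. It is a self-dual lisse sheaf of rank one and weight zero on $Y$. Its trace at an $\mathbb F_q$-point is $(-1)^i\mu(D)$. Hence
\begin{equation}\label{trace}
S_i=(-1)^i\sum_j(-1)^j\,\mathrm{Tr}\big(\mathrm{Frob}_q,H^j_c(Y,\mathcal L)\big).
\end{equation}

\begin{lemma}\label{betti}
We have $\sum_j\dim H^j_c(Y,\mathcal L)\leq3(d+2)^{8N}$.
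\end{lemma}

\begin{proof}
Let $\phi:Y'\to Y$ be the torus of rank $i$ whose fiber at $(f,D)$ is the group of units modulo $D$. By the K\"unneth formula and its sign rule, $R^i\phi_!\Ql\cong\mathcal L$. The squaring map of $Y'$ is finite, and it acts on $R^{i+j}\phi_!\Ql$ by $2^j$. So the Leray spectral sequence degenerates, and it suffices to bound the compactly supported Betti numbers of $Y'$.

The variety $Y'$ is open and closed in the affine scheme defined by
$$F(f)=cDE,\qquad vv'=1+uD.$$
Here $c$ is the constant leading coefficient of $F(f)$, the polynomial $E$ is monic of degree $N-i$, and $\deg v,\deg v'<i$, $\deg u<i-1$. Comparing coefficients gives at most $3N$ equations of degree at most $d$ in at most $5N$ variables. By \cite[Theorem 12]{K}, a subscheme of $\mathbb A^a$ defined by $b$ equations of degree at most $d$ has total compactly supported Betti number at most $3(d+2)^{a+b}$.
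\end{proof}

\begin{proposition}\label{vanishing}
If $n/2\leq i\leq N-n/2$, then $H^j(Y,\mathcal L)=0$ for $j<r$.
\end{proposition}

\begin{proof}
Let $\overline Y$ be the projective variety of triples
$$([f],D,E)\in\mathbb P^n\times\Sym^iC\times\Sym^{N-i}C,\qquad D+E=\dv(s_f),$$
where $D$ has the same degree on all components of $C$. It is finite over $\mathbb P^n$, and $Y$ is the open subset $t\neq0$. Let $K$ be the derived direct image of $\mathcal L$ on $\overline Y$. Since $Y$ is smooth of dimension $n$, we have $K\in{}^pD^{\geq n}$.

We use the following facts from \cite[4.1, 4.2]{BBD}, for a complex in ${}^pD^{\geq a}$. Its restriction to a closed subset which is locally defined by one equation lies in ${}^pD^{\geq a-1}$. Its direct image under a proper map with fibers of dimension $\leq\varphi$ lies in ${}^pD^{\geq a-\varphi}$. On an affine variety, its compactly supported cohomology lies in degrees $\geq a$.

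Fix a component $C_1$ of $C$, and let $D_1,E_1$ be the parts of $D,E$ on $C_1$. The fibers of the maps $([f],D,E)\mapsto D_1$ and $([f],D,E)\mapsto E_1$ have dimension at most
$$\varphi=n-\frac n{2d}+h+1.$$
Indeed, the condition $D_1\leq\dv(s_f)$ is linear in $f$. By (\ref{boundary}), on the hyperplane $t=0$ it forces $\dv(f)$ to contain a fixed divisor of degree at least $i/d-h$. The same argument applies to $E_1$.

Choose $y_1,\ldots,y_r\in C_1$ with distinct images in $\mathbb P^1-\Sigma$. Let $Z\subset\overline Y$ be defined by
$$D\geq3P(y_1+\cdots+y_r),\qquad E\geq3P(y_1+\cdots+y_r).$$
Imposing these conditions one point at a time gives a chain
$$\overline Y=Z_0\supset Z_1\supset\cdots\supset Z_{6Pr}=Z.$$
For $y\in C_1$, the subvariety $y+\Sym^{b-1}C_1$ of $\Sym^bC_1$ is a Cartier divisor, and its complement $\Sym^b(C_1-y)$ is affine. Thus $Z_{l+1}$ is locally defined by one equation in $Z_l$, so that $K|_{Z_l}\in{}^pD^{\geq n-l}$. Moreover, $Z_l-Z_{l+1}$ is proper over an affine variety, with fibers of dimension $\leq\varphi$. It follows that
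$$H^j_c(Z_l-Z_{l+1},K)=0\qquad\hbox{for }j<n-l-\varphi.$$
For large $n$ we have
\begin{equation}\label{range}
(6P+1)r\leq7dr\leq\beta\leq n-\varphi.
\end{equation}
So for $j<r$, the restriction $H^j(Y,\mathcal L)=H^j(\overline Y,K)\to H^j(Z,K)$ is injective.

On $Z$ the divisor of $s_f$ is not reduced, so $t=0$. Let $B\subset Z$ be the inverse image of the closed subset in Proposition \ref{critical}. At a point $([f_0],D,E)$ of $Z$, the stalk of $K$ is the cohomology of $\mathrm{Spec}\,\mathcal O[1/t]$ with coefficients in $\bigotimes_y\bigwedge^{i_y}\Ql[\Omega_y]$, where $i_y$ is the multiplicity of $y$ in $D$. Outside $B$, the hypotheses of Proposition \ref{local} hold, by (\ref{sizes}) and the definition of $Z$. By the Hochschild--Serre spectral sequence, these stalks vanish in degrees $<r$. Hence $H^j(Z-B,K)=0$ for $j<r$.

Finally, the $!$-restriction of $K|_Z$ to $B$ lies in ${}^pD^{\geq n-6Pr}$, and $B$ is projective of dimension at most $n-\beta$. So $H^j_B(Z,K)=0$ for $j<\beta-6Pr$, and in particular for $j<r$ by (\ref{range}). Therefore $H^j(Z,K)=0$ for $j<r$.
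\end{proof}

\begin{proof}[Proof of Theorem \ref{middle}]
By Proposition \ref{vanishing} and Poincar\'e duality, $H^j_c(Y,\mathcal L)=0$ for $j>2n-r$. By \cite[3.3.1]{D}, the eigenvalues of Frobenius on $H^j_c(Y,\mathcal L)$ have absolute value at most $q^{j/2}$. Now combine (\ref{trace}) with Lemma \ref{betti}.
\end{proof}

\section{Proof of Theorem \ref{main}}

Suppose first that the curve $F=0$ is smooth, and that $\mu(F(f))$ takes a single value $\varepsilon=\varepsilon(n)$ on the monic $f$ of degree $n$. We prove that
\begin{equation}\label{normalized}
\#\{f\hbox{ monic}:\ \deg f=n,\ F(f)\hbox{ is irreducible}\}=(1-\varepsilon)\,\mathfrak S(F)\,\frac{q^n}N+O\big(q^{(1-\delta)n}\big).
\end{equation}
Every value $F(f)$ is squarefree. So $-\sum_{D\mid F(f)}\mu(D)\deg D$ equals $N$ if $F(f)$ is irreducible, and $0$ otherwise. Thus $N$ times the left side of (\ref{normalized}) is $-\sum_i iS_i$. Passing to the complementary divisor gives
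$$S_{N-i}=\varepsilon S_i.$$

For $i\leq n$, the monic $f$ of degree $n$ are equidistributed modulo any $D$ of degree $i$. So $S_i=c_iq^n$, where
$$\sum_{i\geq0}c_iu^i=\prod_\pi\big(1-\rho(\pi)(u/q)^{\deg\pi}\big).$$
The number $\rho(\pi)$ counts the closed points of the curve $F=0$ which have residue degree one over $\pi$. Let $\zeta$ be the zeta function of this curve, written as a power series. The product above is then $\zeta(u/q)^{-1}$ times an Euler product which converges absolutely for $|u|<q^{1/2}$. By Weil's theorem, it is holomorphic in this disc and vanishes at $u=1$. For $|u|<1$ we have $\prod_\pi(1-(u/q)^{\deg\pi})=1-u$. Dividing by this product and applying Abel's theorem identifies the derivative at $u=1$. We obtain
$$c_i=O(q^{-i/4}),\qquad\sum_{i\geq0}c_i=0,\qquad-\sum_{i\geq0}ic_i=\mathfrak S(F).$$
So the terms with $i<n/2$ or $i>N-n/2$ contribute
$$-q^n\sum_{i<n/2}\big(i+\varepsilon(N-i)\big)c_i=(1-\varepsilon)\,\mathfrak S(F)\,q^n+O(nq^{7n/8})$$
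to $-\sum_i iS_i$. By Theorem \ref{middle}, the other terms contribute
$$O\big(n^2(d+2)^{8dn}q^{n-n/(1600d^2)}\big).$$
The hypothesis on $q$ gives $(d+2)^{8d}\leq q^{1/(3200d^2)}$. This proves (\ref{normalized}).

Now let $F$ be as in Theorem \ref{main}. For large $n$, an irreducible value $F(f)$ is prime to $M$. Let $\mathcal A$ be the set of polynomials $a$ with $\deg a<\deg M$ such that $F(a)$ is prime to $M$. Each $f$ of degree $n$ with $F(f)$ prime to $M$ can be written uniquely as
$$f=a+bMg,\qquad a\in\mathcal A,\quad b\in\mathbb F_q^\ast,\quad g\hbox{ monic of degree }n-\deg M.$$
Put $F_{a,b}(T,X)=F(T,a+bMX)$. This polynomial is primitive and irreducible, has no local obstruction, and has the same $d$ and $P$ as $F$. The curve $F_{a,b}=0$ has no points with $M(T)=0$. It is therefore isomorphic to the part $M(T)\neq0$ of the curve $F=0$, which is smooth. By Theorem \ref{periodic}, $\mu(F_{a,b}(g))$ takes a single value $\varepsilon_{a,b}$ on these $g$. So (\ref{normalized}) applies to $F_{a,b}$.

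The mean of the $\varepsilon_{a,b}$ is $\bar\mu_F(n)$. Moreover,
$$|\mathcal A|=q^{\deg M}\prod_{\pi\mid M}\Big(1-\frac{\rho(\pi)}{|\pi|}\Big),\qquad
\mathfrak S(F_{a,b})=\mathfrak S(F)\prod_{\pi\mid M}\Big(1-\frac{\rho(\pi)}{|\pi|}\Big)^{-1}.$$
Summing (\ref{normalized}) over the $(q-1)|\mathcal A|$ pairs $(a,b)$ gives Theorem \ref{main}. \qed

\end{document}
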